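\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hp}{\mathbb{H}\mathrm{P}^1}
\newcommand{\cp}{\mathbb{C}\mathrm{P}^1}
\newcommand{\Hy}{\mathrm{H}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{jthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Monodromy groups of $\hp$-structures]{Monodromy groups of $\hp$-structures\\ on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a closed oriented four-manifold $M$, we determine which dense representations of $\pi_1(M)$ into $\mathrm{PSL}_2(\mathbb H)$ become monodromies of flat conformal structures once finitely many handles $S^1\times S^3$ are added to $M$. The signature and the second Stiefel--Whitney class are the only obstructions, and the monodromy along the new handles can be prescribed at will. This is a four-dimensional counterpart of the theorems of Gallo--Kapovich--Marden and Gupta on $\cp$-structures. It follows that every closed spin four-manifold of signature zero becomes conformally flat after connected sum with copies of $S^1\times S^3$, which sharpens a theorem of Kapovich. The proof combines bending, the $h$-principle for open manifolds, and Agol's virtual fibering theorem.
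\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented smooth four-manifold with fundamental group $\Pi$. For $k\geq 0$ let
\[
M_k=M\,\#\,k(S^1\times S^3),
\]
so that $\pi_1(M_k)=\Pi*F_k$, where $F_k$ is free of rank $k$. Let $\mathcal P(M_k)$ be the space of \textit{$\hp$-structures} on $M_k$. These are maximal oriented atlases with values in the quaternionic projective line $\hp=S^4$ and transition maps in $G=\mathrm{PSL}_2(\mathbb H)\cong \mathrm{SO}_0(5,1)$. By Liouville's theorem they are the same as conformal classes of conformally flat metrics. Each has a monodromy representation, and this defines a map
\[
\Phi_k:\mathcal P(M_k)\to \operatorname{Hom}(\Pi*F_k,G)/G .
\]

For $\rho:\Pi\to G$, let $w_2(\rho)\in H^2(M;\Z/2)$ be the obstruction to lifting $\rho$ to $\mathrm{SL}_2(\mathbb H)$, and consider the conditions
\begin{equation}\label{star}
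\sign(M)=0\qquad\text{and}\qquad w_2(\rho)=w_2(M).
\end{equation}
We prove:

\begin{thm}\label{thm1}
Let $\rho:\Pi\to G$ have dense image. If \eqref{star} holds, then for all sufficiently large $k$, every representation of $\Pi*F_k$ that extends $\rho$ is the monodromy of an $\hp$-structure on $M_k$. If \eqref{star} fails, then no extension of $\rho$ is such a monodromy, for any $k$.
\end{thm}

In particular the extension can be trivial on $F_k$, and then the monodromy group is exactly $\rho(\Pi)$. When $M$ is spin and has signature zero, \eqref{star} says just that $\rho$ lifts to $\mathrm{SL}_2(\mathbb H)$.

\medskip

The problem of realizing a given group of M\"obius transformations as a monodromy group goes back to Poincar\'e. On closed surfaces it was solved by Gallo, Kapovich and Marden.

\begin{jthm}[\cite{GKM}]
A representation of a closed oriented surface group of genus at least two into $\mathrm{PSL}_2(\mathbb C)$ is the monodromy of a $\cp$-structure if and only if it is non-elementary and lifts to $\mathrm{SL}_2(\mathbb C)$.
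\end{jthm}

Gupta \cite{Gupta} solved it on punctured surfaces, for regular singularities none of which is apparent; see also \cite{FG}. These theorems show that a sufficiently non-degenerate representation meets at most a topological obstruction. Their proofs assemble the surface from pairs of pants or from ideal triangles, and are specific to dimension two.

In higher dimensions, even the existence of a flat conformal structure is poorly understood. Kuiper \cite{Kuiper} showed that the sphere is the only closed simply connected example, and further obstructions are given in \cite{Ruffoni}. The closest earlier result to ours is due to Kapovich, who was motivated by Taubes's theorem \cite{Taubes} on anti-self-dual metrics.

\begin{jthm}[\cite{Kap}]
For every closed connected spin four-manifold $M$ there is a closed orientable four-manifold $N$ such that $M\#N$ is conformally flat.
\end{jthm}

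There $N$ is constructed from a triangulation of $M$, and the monodromy is not prescribed. We show that handles are all that one needs to add. This is the main step towards Theorem \ref{thm1}, and it requires no density.

\begin{thm}\label{thm2}
A representation $\rho:\Pi\to G$ extends to the monodromy of an $\hp$-structure on $M_k$ for some $k$ if and only if \eqref{star} holds. In that case it does so for all sufficiently large $k$.
\end{thm}

Taking $\rho$ to be trivial gives:

\begin{cor}\label{cor1}
If $M$ is spin and has signature zero, then $M\#k(S^1\times S^3)$ is conformally flat for all large $k$. If $M$ is simply connected, both conditions are necessary.
\end{cor}

So in Kapovich's theorem one can take $N=\overline M\#k(S^1\times S^3)$. For every finitely presented group $\Pi$, some $\Pi*F_k$ is the fundamental group of a closed conformally flat four-manifold, since $\Pi$ is the fundamental group of a closed hypersurface in $\R^5$. The manifolds $(S^2\times S^2)\#k(S^1\times S^3)$ are conformally flat for large $k$; we know of no earlier conformally flat closed four-manifold with free fundamental group and $b_2>0$.

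We also obtain an answer to Poincar\'e's problem for dense groups, and a version of Theorem \ref{thm1} in which $k$ does not depend on the representation.

\begin{cor}\label{cor2}
\textup{(a)} Every finitely generated dense subgroup of $G$ is the monodromy group of an $\hp$-structure on a connected sum of copies of $S^1\times S^3$.

\textup{(b)} Let $M$ be simply connected and spin, with signature zero. For all large $k$, the image of $\Phi_k$ contains every representation of $F_k$ under which two of the standard generators generate a dense subgroup.
\end{cor}

\textit{On the proof.} The $h$-principle for open manifolds gives a structure with monodromy $\rho$ on the complement of a ball. Its boundary is an immersed three-sphere, which we call a \textit{hole}. We show that every hole can be filled by using up finitely many copies of certain immersed four-balls, called \textit{plugs}, taken from one finite list. Each use of a plug is a $0$-surgery. The operation is related to bubbling of $\cp$-structures \cite{GKM,CDF}, and the strategy of reducing to finitely many local models is borrowed from Borman, Eliashberg and Murphy \cite{BEM}.

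We find the plugs inside structures on $Z\times S^1$, where $Z$ is a closed hyperbolic three-manifold, by bending. Using these manifolds directly would add $\pi_1(Z)$ to the fundamental group. But $Z$ virtually fibers over the circle \cite{Agol}, so it has large covers that become handlebodies when a relatively small subset is removed (compare Lackenby \cite{Lack}). Removing this subset creates new holes. The cost of filling them grows with the size of the subset, whereas the number of plugs grows with the degree of the cover. For a suitable cover there are more than enough plugs to fill all the holes.

\smallskip

The argument gives no useful bound on $k$. Handles are unavoidable in Theorem \ref{thm2}, by Kuiper's theorem, but we do not know whether they are needed in Theorem \ref{thm1}. Nor do we know whether these results hold in dimension five or more. Bowen's lower bound for Cheeger constants of free Kleinian groups in even dimensions \cite{Bowen} suggests that our counting argument does not extend.

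\section{Preliminaries}

\subsection{$\hp$-structures}\label{basic}

All manifolds are smooth and oriented, and may be disconnected or have boundary. A \textit{structure} is an $\hp$-structure. An \textit{embedding} between four-manifolds with structures is an injective map given in charts by elements of $G$. We identify $S^4$ with $\R^4\cup\{\infty\}$, and write $\Hy^n$ for real hyperbolic space.

A \textit{$0$-surgery} removes two disjoint smooth balls and glues the resulting boundary spheres, compatibly with the orientation. It either forms a connected sum of two components, or adds a summand $S^1\times S^3$ to one. We use three standard facts.

\begin{itemize}
\item[(i)] The connected sum of two manifolds with structures carries a structure that agrees with the given ones outside two small balls \cite{Kul}. The manifold $S^1\times S^3=(\R^4\setminus\{0\})/(x\sim 2x)$ carries a structure.
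\item[(ii)] For a closed connected $X$, the monodromies of structures on $X$ form an open subset of $\operatorname{Hom}(\pi_1X,G)$. This is the Ehresmann--Thurston principle; see \cite{Goldman}.
\item[(iii)] Let $x_1,\dots,x_k$ be the standard generators of $F_k$, and let $a$ lie in the subgroup generated by $\Pi$ and the $x_j$ with $j\ne i$. The automorphism that sends $x_i$ to $x_ia$, and fixes $\Pi$ and the other $x_j$, is induced by a diffeomorphism of $M_k$. This diffeomorphism slides one foot of the $i$-th handle around $a$.
\end{itemize}

\subsection{Formal structures and holes}

Let $X$ be a connected manifold and $\rho:\pi_1X\to G$. Pulling back $T\Hy^5$ by an equivariant map $\widetilde X\to \Hy^5$ defines an oriented rank five bundle $E_\rho$ over $X$, with $w_2(E_\rho)=w_2(\rho)$. Sending a unit vector to the endpoint of its geodesic ray identifies the unit sphere bundle of $E_\rho$ with the flat $S^4$-bundle of $\rho$.

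If $\dim X=4$, a developing map with monodromy $\rho$ thus gives a unit section $s$ of $E_\rho$ and an isomorphism $TX\to s^\perp$. Together they give an orientation-preserving isomorphism
\[
TX\oplus\R\to E_\rho .
\]
Any such isomorphism is called a \textit{formal structure} with monodromy $\rho$.

\begin{lem}\label{formal}
The closed manifold $M$ has a formal structure with monodromy $\rho$ if and only if \eqref{star} holds.
\end{lem}

\begin{proof}
The bundle $E_\rho\oplus\R$ is isomorphic to the flat $\R^{5,1}$-bundle of $\rho$. So $p_1(E_\rho)=0$ in $H^4(M;\Z)=\Z$, whereas $p_1(TM)=3\sign(M)$. Hence \eqref{star} is necessary. Conversely, two oriented rank five bundles with the same $w_2$ are isomorphic off a ball, since $\pi_1\mathrm{SO}(5)=\Z/2$ and $\pi_2\mathrm{SO}(5)=0$. They then differ by an element of $\pi_3\mathrm{SO}(5)=\Z$, which is detected by $p_1$.
\end{proof}

An immersion $f:S^3=\partial B^4\to S^4$ has an \textit{inner side}: the side on which an orientation-preserving extension to a collar in $B^4$ lies.

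\begin{defn}
A \textit{hole} is an immersion $S^3\to S^4$ that is regularly homotopic to the boundary of an orientation-preserving embedding of $B^4$.
\end{defn}

\begin{thm}[Smale, Hirsch, Phillips, Gromov]\label{hprin}
Let $X$ be a compact connected four-manifold. Let $A\supset\partial X$ be a compact, possibly empty, submanifold of codimension zero with $X\setminus A$ connected, and let $B\subset X\setminus A$ be a closed ball. Suppose that a formal structure on $X$ with monodromy $\rho$ is induced near $A$ by a structure. Then that structure extends from $A$ to a structure on $X\setminus\inte B$ with monodromy $\rho$, whose formal structure is homotopic relative to $A$ to the given one. Its developing map restricts to a hole on $\partial B$.
\end{thm}

The extension is the relative $h$-principle for maps of an open manifold transverse to a foliation \cite{Phillips,Gromov,EM}, applied to the flat $S^4$-bundle. The last assertion follows from the classification of immersions \cite{Smale,Hirsch}, because the formal structure extends across $B$.

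\subsection{Structures on $Z\times S^1$}\label{zs1}

Write points of $\R^4=\R^3\times\R$ as $(x,t)$, and let $S^2$ be the unit sphere of $\R^3\times\{0\}$. Let $Z=\Hy^3/\Gamma$ be a closed hyperbolic three-manifold, and regard $\Gamma$ as a subgroup of $G$ with limit set $S^2$. Let $\rho_\kappa:\Gamma\to G$ be a smooth family of representations with $\rho_0$ the inclusion.

For small $\kappa$, the representation $\rho_\kappa$ is convex cocompact, with limit set $\Lambda_\kappa$, and there are equivariant diffeomorphisms
\[
\Psi_\kappa:\Hy^3\times S^1\to S^4\setminus\Lambda_\kappa
\]
that depend continuously on $\kappa$. This is the usual stability of convex cocompact groups (see \cite{JM,GW}). Concretely, deform the totally geodesic $\Hy^3\subset\Hy^5$ equivariantly. Since $Z$ is compact, its second fundamental form stays small, and $\Psi_\kappa$ sends a unit normal vector to the endpoint of its ray.

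The map $\Psi_0$ sends one of the circles $\{p\}\times S^1$ to the \textit{vertical axis} $(\{0\}\times\R)\cup\{\infty\}$. By continuity, for small $\kappa$ the vertical axis generates $\pi_1(S^4\setminus\Lambda_\kappa)=\Z$.

We equip $Z\times S^1$ with the structure $\sigma_\kappa$ whose developing map is
\[
(p,\theta)\mapsto\Psi_\kappa(p,3\theta).
\]
Its monodromy is trivial on the circle factor. Thus $\Hy^3\times S^1$ becomes the connected three-fold cover of $S^4\setminus\Lambda_\kappa$. The next lemma is the reason for taking an odd degree.

\begin{defn}
A structure on $Z\times S^1$ \textit{bounds formally} if its monodromy $\rho$ is trivial on the circle factor, and its formal structure is homotopic to the boundary restriction of an isomorphism $T(Z\times D^2)\to E_\rho$. Here the outward normal plays the role of the summand $\R$.
\end{defn}

\begin{lem}\label{bounds}
For small $\kappa$, the structure $\sigma_\kappa$ bounds formally.
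\end{lem}

\begin{proof}
By continuity we may take $\kappa=0$. Then $E_\rho=TZ\oplus\R^2=T(Z\times D^2)$. Up to homotopy, the formal structure of $\sigma_0$ is the identity on $TZ$, and takes the summand $\R$ and the vector $\partial_\theta$ to $e^{3i\theta}$ and $ie^{3i\theta}$. The boundary restriction of the identity takes them to $e^{i\theta}$ and $ie^{i\theta}$. Since $Z$ is parallelizable, the two differ by the loop $\theta\mapsto I_3\oplus e^{2i\theta}$ in $\mathrm{SO}(5)$, which is null-homotopic.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Step 1: plugs and bending}

\begin{defn}[Plug]\label{plug}
A \textit{plug} is a pair of subsets of $\R^4$ of the form
\begin{align*}
Q&=\Big\{(x,t):\ \frac{|x-x_0|^2}{r_+^2}+\frac{(t-h(x))^2}{b^2}\le 1\Big\},\\
C&=\{(x,t):\ |x-x_0|<r_-,\ \ h(x)-2b<t<t_0\},
\end{align*}
where $0<r_-<r_+$, $b>0$, the function $h$ is smooth, and $t_0>b+\sup h$. Thus $Q$ is a smooth ball and $C$ is a column passing through it. The set $C\setminus Q$ has a lower component $C_-$ and an upper component $C_+$.

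A \textit{copy} of the plug in a manifold $W$ with a structure is a pair of embeddings into $\inte W$, namely $\alpha$ defined near $S^4\setminus\inte Q$ and $\beta$ defined on $C$, such that for $p\in S^4\setminus\inte Q$ and $p'\in C$,
\[
\alpha(p)=\beta(p')\iff p=p'\in\overline{C_-}.
\]
Its \textit{support} is the union of the images of $\alpha$ and $\beta$. Copies are \textit{disjoint} if their supports are.
\end{defn}

In other words, the column leaves the ball $S^4\setminus Q$ through the lower face of $Q$, and emerges from the upper face on a different sheet. A plug allows us to enlarge an embedded domain.

\begin{lem}\label{use}
Let $U$ be a manifold with a structure, and use a chart to identify an open subset of $U$ with a neighborhood of $Q\cup\overline C$. Let $V\subset U$ be an open set containing $Q\cup C_-$, and let $e:V\to W$ be an embedding. Suppose that $W$ contains a copy of $(Q,C)$ whose support misses $e(V)$. Then the open set
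\[
V'=\big(V\setminus(Q\cup\overline{C_+})\big)\cup C
\]
has an embedding $e'$ into a manifold $W'$ obtained from $W$ by one $0$-surgery. The surgery and the image of $e'$ are confined to the union of $e(V)$ and the support, and $e'=e$ outside $Q\cup\overline C$.
\end{lem}

\begin{proof}
Remove the open balls $e(\inte Q)$ and $\alpha(S^4\setminus Q)$ from $W$, and identify $e(p)$ with $\alpha(p)$ for $p\in\partial Q$. The result $W'$ has a structure: along the seam, use the chart given by $e^{-1}$ outside $Q$ and by $\alpha^{-1}$ inside $Q$.

Set $e'=e$ on $V\setminus(Q\cup\overline{C_+})$, which meets $C$ exactly in $C_-$, and set $e'=\beta$ on $C\setminus C_-$. Near the lower face of $Q$ we have $\beta=\alpha$ by analytic continuation, so there $e'$ is the identity in the chart along the seam. Hence $e'$ is locally M\"obius. It is injective because $\beta(C\setminus C_-)$ misses both $e(V)$ and the removed ball $\alpha(S^4\setminus Q)$.
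\end{proof}

We shall find plugs in the structures of \S\ref{zs1}. This requires control of the limit set.

\begin{defn}
A function on a round sphere in $\R^3$ is \textit{admissible} if it is a uniform limit of functions
\begin{equation}\label{pl}
a+\sum_{i=1}^n w_i\max(\ell_i,0),
\end{equation}
where the $w_i$ are real, $a$ and the $\ell_i$ are affine functions, and the sets $\{\ell_i=0\}$ meet the sphere in pairwise disjoint circles.
\end{defn}

By piecewise linear interpolation, a continuous function of one linear coordinate is admissible. So is the sum of a constant and two such functions, for possibly different coordinates, that are supported in disjoint closed caps.

\begin{prop}\label{bend}
Let $g$ be admissible on $S^2$, and let $\delta>0$. There are a closed hyperbolic three-manifold $\Hy^3/\Gamma$ and a family $\rho_\kappa$ as in \S\ref{zs1} such that, for all small $\kappa>0$, the limit set $\Lambda_\kappa$ lies within distance $\delta\kappa$ of $\{(x,\kappa g(x)):x\in S^2\}$.
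\end{prop}

\begin{proof}
Regard $\Hy^4$ as the unit ball of $\R^4$, with center $o$, and $\Hy^3$ as its slice $t=0$. For a plane $P\subset\Hy^3$ not containing $o$, let $R_P(\theta)$ be the rotation of $\Hy^4$ about $P$ that, for small $\theta>0$, raises the side of $P$ away from $o$. For $x\in S^2$,
\begin{equation}\label{first}
R_P(\theta)(x,0)=(x,\theta\,\ell_P(x))+O(\theta^2),
\end{equation}
where $\ell_P$ is affine, vanishes on $\partial P$, and is positive on the cap beyond $P$.

Identify $\Hy^3$ with the hyperbolic space of the form $q=y_1^2+y_2^2+y_3^2-7y_0^2$. The planes $v^\perp$ with $v\in\Z^4$ are dense among all planes. So, at the cost of an error less than $\delta/2$, we may assume that $g$ has the form \eqref{pl} with $\ell_i=\ell_{P_i}$, where the planes $P_i=v_i^\perp$ have $v_i\in\Z^4$, have disjoint closures, and miss $o$. We may also assume that $a=0$. Indeed, $a(x)\partial_t$ is the restriction to $S^2$ of a Killing field of $\Hy^4$, and we can conjugate $\rho_\kappa$ by its flow for time $\kappa$.

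\smallskip
\textit{The lattice.} Fix $R\geq1$ larger than every $d(o,P_i)$. Following Millson \cite{Millson}, let $\Gamma$ be the congruence subgroup of a large level $N$ in $\mathrm{SO}_0(q,\Z)$. It is torsion-free. It is cocompact because $q$ does not represent zero over $\mathbb Q$.

For $v\in\Gamma v_i$ and $v'\in\Gamma v_j$ we have $\langle v,v'\rangle\equiv\langle v_i,v_j\rangle$ modulo $N$. So this product either equals $\langle v_i,v_j\rangle$ or is large in absolute value. If $i=j$, equality gives $q(v-v')=0$, and so $v=v'$. Hence for large $N$ the planes in the orbits $\Gamma P_i$ are pairwise disjoint, and distinct planes in one orbit are at distance at least $1$. Only finitely many integer vectors of a given norm define planes within distance $R$ of $o$. So for large $N$, all our planes other than $P_1,\dots,P_n$ are at distance at least $R$ from $o$.

\smallskip
\textit{The deformation.} Give the planes in $\Gamma P_i$ the weight $w_i$, and bend along all of them \cite{JM}. That is, let $L_1,\dots,L_s$ be the planes separating $o$ from $\gamma o$, in order, with weights $u_1,\dots,u_s$, and put
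\[
\rho_\kappa(\gamma)=R_{L_1}(\kappa u_1)\cdots R_{L_s}(\kappa u_s)\,\gamma .
\]
This is a representation, and $\Lambda_\kappa$ is the set of accumulation points of its orbit of $o$.

\smallskip
\textit{The estimate.} The plane $L_j$ lies on a Euclidean two-sphere of radius $r_j=1/\sinh d(o,L_j)$, which encloses $\gamma o$ in $\R^3$. Rotations about any two round two-spheres are conjugate by a similarity. So there is a universal constant $c$ such that, for $|\theta|\le 1/c$, the rotation $R_{L_j}(\theta)$ moves points within distance $r_j$ of $\gamma o$ by at most $c|\theta|r_j$.

Among any $n+1$ consecutive planes $L_j$, two lie in the same orbit. Therefore $d(o,L_{j+n})\ge d(o,L_j)+1$, and so $\sum_{j\ge i}r_j\le 2nr_i$. Let $w=\max|w_i|$, and suppose that $2ncw\kappa\le1$. By downward induction on $i$, the product $R_{L_i}(\kappa u_i)\cdots R_{L_s}(\kappa u_s)$ moves $\gamma o$ by at most
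\[
cw\kappa\sum_{j\ge i}r_j\le 2ncw\kappa\, r_i\le r_i .
\]
In particular, the rotations about the planes at distance at least $R$ from $o$ together move $\gamma o$ by at most $2ncw\kappa/\sinh R$.

The remaining rotations are about those $P_i$ that separate $o$ from $\gamma o$. Their product is $(1+O(\kappa))$-Lipschitz on the unit ball. Let $\gamma o$ tend to a point $x\in S^2$. By \eqref{first}, every limit of $\rho_\kappa(\gamma)o$ lies within
\[
2ncw\kappa/\sinh R+O(\kappa^2)
\]
of $(x,\kappa g(x))$, uniformly in $x$. The numbers $n$, $c$ and $w$ were fixed before $R$, so it suffices to take $R$ large.
\end{proof}

\begin{defn}
A plug is \textit{realizable} if, for some closed hyperbolic three-manifold $Z$, there is a structure on $Z\times S^1$ that bounds formally and contains a copy of the plug supported in $\Delta\times S^1$, where $\Delta\subset Z$ is a smooth closed ball.
\end{defn}

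These conditions persist when $Z$ is replaced by a finite cover.

\begin{cor}\label{real}
Let $g:\R^3\to\R$ be smooth and bounded, and admissible on the sphere $|x-x_0|=r$. Let $0<r_-<r<r_+$, $b_0>0$ and $t_1>b_0+\sup g$. For all small $\kappa>0$, the plug with $h=\kappa g$, $b=\kappa b_0$ and $t_0=\kappa t_1$ is realizable.
\end{cor}

\begin{proof}
After a similarity we may assume that $x_0=0$ and $r=1$. Choose $\delta>0$ with $1/r_+^2+(2\delta/b_0)^2<1$, and apply Proposition \ref{bend}. For small $\kappa$ we get $\Lambda_\kappa\subset\inte Q\setminus\overline C$.

A small ball neighborhood of $S^4\setminus\inte Q$ and the column $C$ are simply connected, and have compact closures in $S^4\setminus\Lambda_\kappa$. Lift them to the three-fold cover $\Hy^3\times S^1$ by maps $\alpha$ and $\beta$ that agree on $C_-$. The vertical axis runs through $C$ from $C_-$ to $C_+$, and returns in $S^4\setminus Q$. Since it generates $\pi_1(S^4\setminus\Lambda_\kappa)$, the lifts differ on $C\cap\overline{C_+}$ by a non-trivial deck transformation. Thus $(\alpha,\beta)$ is a copy of the plug.

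Its support lies over a ball in $\Hy^3$. By residual finiteness, that ball embeds in a finite cover of $\Hy^3/\Gamma$. Lemma \ref{bounds} completes the proof.
\end{proof}

\subsection{Step 2: filling the holes}

We shall choose a finite list of realizable plugs. A \textit{kit} will mean a collection of disjoint copies, one for each plug in the list.

\begin{defn}
An immersion $f:S^3\to S^4$ is \textit{fillable at cost $c$} if the following holds whenever a manifold $W$ with a structure contains $c$ disjoint kits. There is a manifold obtained from $B^4\sqcup W$ by $0$-surgeries in $\inte B^4$ and in the supports of these kits, with a structure that agrees with that of $W$ outside the supports, and whose developing map restricts to $f$ on $\partial B^4$.
\end{defn}

\begin{prop}\label{fill}
There is a finite list of realizable plugs for which every hole is fillable at some finite cost.
\end{prop}

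The issue is to push an immersed hypersurface slightly towards its inner side. We first treat a flat model, in which a half-space is raised by a small height $\kappa$ over a compact set $K$, and we try to enlarge $K$. Write $B_r$ for the open ball of radius $r$ about the origin of $\R^3$. For compact $K\subset B_6$, put
\[
D(K,s)=\{(x,t):\ x\in B_7,\ \ -1<t<s+\kappa\,\mathbf 1_K(x)\}.
\]

\begin{defn}[Move]
Let $K,K'\subset B_6$ be compact. There is a \textit{move} from $K$ to $K'$ if there are an open round ball $B$ with $\overline B\subset B_4$ and a smooth function $g:\R^3\to[0,1]$ such that
\begin{itemize}
\item $g$ is admissible on $\partial B$, and $g=1$ near $K'\cap\partial B$;
\item $K$ contains $\supp g$ and $K'\setminus B$.
\end{itemize}
\end{defn}

\begin{lem}\label{onemove}
Fix a move from $K$ to $K'$, and $0<\eta<1$. For all small $\kappa>0$ there is a realizable plug, with $Q\cup\overline C\subset B_4\times[-2\kappa,2\kappa]$, that has the following property. If the set $V$ of Lemma \ref{use} contains $D(K,0)$, then it contains $Q\cup C_-$, and $V'$ contains $D(K',-\eta\kappa)$.
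\end{lem}

\begin{proof}
Let $B$ have center $x_0$ and radius $r$. Choose $r_-<r<r_+$ so close to $r$ that the shell $r_-\le|x-x_0|\le r_+$ lies in $B_4$, and $g=1$ on its intersection with $K'$. Take the plug with
\[
h=\kappa(g-\eta/2),\qquad b=\kappa\eta/4,\qquad t_0=2\kappa .
\]
It is realizable for small $\kappa$ by Corollary \ref{real}.

The set $Q\cup C_-$ lies below the graph of $\kappa g$, and so it lies in $D(K,0)$. The set $Q\cup\overline{C_+}$ lies strictly above the graph of $\kappa(g-\eta)$, which is also the bottom of $C$. Hence, among points with $x\in B_7$ and $t>-1$, the set $V'$ contains
\begin{itemize}
\item all those with $t\le\kappa(g(x)-\eta)$;
\item all those with $|x-x_0|<r_-$ and $t<2\kappa$;
\item all those in $D(K,0)$ with $|x-x_0|>r_+$.
\end{itemize}
The first family includes the points with $t<-\eta\kappa$, and the points of $D(K',-\eta\kappa)$ over the shell. The other two include the remaining points of $D(K',-\eta\kappa)$, since $K'\setminus B\subset K$.
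\end{proof}

Vertical translations are M\"obius transformations. So the same plug also takes $D(K,s)$ to $D(K',s-\eta\kappa)$, for $-\kappa\le s\le0$.

For open sets $O,O'\subset B_6$, write $O\rightsquigarrow O'$ if every compact subset of $O'$ can be reached from some compact subset of $O$ by finitely many moves, possibly none. This relation is transitive.

\begin{lem}\label{game}
If $O\subset B_6$ and $N\subset B_4$ are open, then $O\rightsquigarrow O\cup N$.
\end{lem}

\begin{proof}
Let $B$ be a round ball with $\overline B\subset B_4$, and let $T\subset\partial B$ be empty, a pair of points, a circle, or all of $\partial B$. We first show that
\begin{equation}\label{rule}
\partial B\setminus T\subset O\quad\Longrightarrow\quad O\rightsquigarrow(O\cup B)\setminus T .
\end{equation}
Let $K'\subset(O\cup B)\setminus T$ be compact. There is a smooth admissible function $\partial B\to[0,1]$ that vanishes near $T$ and equals $1$ near $K'\cap\partial B$. In the four cases, it is the constant $1$, or $1$ minus two rotationally symmetric bumps, or a function of one linear coordinate, or $0$. Its support lies in $O$. Extend it radially to a thin shell and cut off, to obtain a function $g$ supported in $O$. Then there is a move from $\supp g\cup(K'\setminus B)\subset O$ to $K'$. This proves \eqref{rule}.

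We now prove the lemma under the hypothesis that $N\setminus S\subset O$, where $S$ is a round sphere of dimension $j\le 2$, or $S=\R^3$ and $j=3$. For $j=3$ the hypothesis is vacuous, so this suffices. We use induction on $j$, the case $j=-1$ of the empty sphere being trivial.

A compact subset of $O\cup N$ is covered by $O$ and finitely many small balls $B$ centered on $S$, such that $\overline B\subset N$ and $T=S\cap\partial B$ is a round $(j-1)$-sphere. The hypothesis persists when $O$ is enlarged, so it is enough to show that $O\rightsquigarrow O\cup B$ for one such ball. By \eqref{rule}, we have $O\rightsquigarrow O_1=(O\cup B)\setminus T$. The open set $N_1=(O\cup B)\cap B_4$ satisfies $N_1\setminus T\subset O_1$. By induction, $O_1\rightsquigarrow O_1\cup N_1=O\cup B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fill}]
\textit{The list.} Let $m=10^5$, and let $r_i=2-i/m$ for $0\le i\le m$. For each $1\le i\le m$ and each subset $Y$ of the finite set $\frac1{100m}\Z^3\cap B_{11}$, put
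\begin{align*}
O&=\{x\in B_6:\ \dist(x,Y)<r_i+0.6/m\},\\
K'&=\{x\in\overline{B_5}:\ \dist(x,Y\cup\{0\})\le r_i+0.4/m\}.
\end{align*}
Then $K'\subset O\cup B_3$. By Lemma \ref{game}, fix a sequence of moves from a compact set $K\subset O$ to $K'$. There are finitely many pairs $(i,Y)$; let $n\ge1$ bound the lengths of these sequences. Set $\eta=1/(6mn)$, and fix $\kappa<1/10$ small enough that Lemma \ref{onemove} applies to all the moves. Our list consists of the resulting plugs.

Let $\lambda=\kappa/(2m)$ and $\Theta=\overline{B_4}\times[-\frac12,\frac12]$. The sequence for $(i,Y)$ uses at most $n$ kits. Since $n\eta\kappa=\lambda/3$, it turns an embedded open set $V\supset D(K,-\lambda/3)$ into one that contains
\begin{equation}\label{after}
(V\setminus\Theta)\cup D(K',-2\lambda/3).
\end{equation}

\smallskip
\textit{Parallel hypersurfaces.} Let $f:S^3\to S^4$ be any immersion, and give $S^3$ the induced metric. Let $f^t$ be the parallel immersion at signed distance $t$ towards the inner side. For small $\delta_0>0$, the map $(x,t)\mapsto f^t(x)$ defines a structure on $U=S^3\times[-\delta_0,\delta_0]$. If one graph in $U$ is fillable, then so is any graph strictly below it, since we can attach the region between them.

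We claim that for some $a>0$,
\begin{equation}\label{push}
f^{-a}\text{ is fillable}\quad\Longrightarrow\quad f^{a/2}\text{ is fillable}.
\end{equation}

Let $\varepsilon>0$ be small, and let $X\subset S^3$ be a maximal $\varepsilon$-separated set. By volume comparison, a ball of radius $20\varepsilon$ contains fewer than $m$ points of $X$. So $X$ can be partitioned into sets $X_1,\dots,X_m$, in each of which the points are more than $20\varepsilon$ apart. Put $a=\kappa\varepsilon/4$ and $s_i=-a-i\lambda\varepsilon$. Let $A_i$ be the closed $r_i\varepsilon$-neighborhood of $X_1\cup\dots\cup X_i$, and let
\[
V_i=\{(x,t)\in U:\ t<s_i+\kappa\varepsilon\,\mathbf 1_{A_i}(x)\}.
\]
Since $A_0=\emptyset$ and $A_m=S^3$, we have $V_0=\{t<-a\}$ and $V_m=\{t<a\}$.

Take a filling of $f^{-a}$ that leaves $n|X|$ kits unused, and attach $S^3\times[-\delta_0,-a]$ to it. Then $V_0$ is embedded as a collar of the boundary, away from the unused kits. We show by induction that, after $0$-surgeries, an open set containing $V_i$ is embedded, with no change near $t=-\delta_0$.

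Let $\xi\in X_i$. Near $(\xi,s_{i-1})$, use normal coordinates on $S^3$ together with $t-s_{i-1}$, all divided by $\varepsilon$. As $\varepsilon\to0$, these coordinates become uniformly close to a M\"obius chart on the region $B_{12}\times[-2,2]$, and rescaled distances on $S^3$ become uniformly close to Euclidean ones. This is uniform in $\xi$. Fix $\varepsilon$ so that both errors are less than $\min(\lambda/3,\,0.1/m)$, and identify subsets of $\R^4$ with subsets of $U$ by the M\"obius chart.

Take the points of $X_1\cup\dots\cup X_{i-1}$ within distance $10\varepsilon$ of $\xi$, and round their coordinates to obtain a set $Y\subset\frac1{100m}\Z^3$. For the sets $K$ and $K'$ attached to $(i,Y)$, the margins we have left give
\[
D(K,-\lambda/3)\subset V_{i-1}\qquad\text{and}\qquad V_i\cap\Theta\subset D(K',-2\lambda/3).
\]
Perform the sequence of moves for $(i,Y)$ in this chart. Do this for every $\xi\in X_i$; the regions $B_7\times(-1,1)$ of these charts are disjoint. Outside the boxes $\Theta$, the set $V_i$ is contained in $V_{i-1}$. By \eqref{after}, the new embedded open set contains $V_i$. By Lemma \ref{use} it misses the kits not yet used. This completes the induction.

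Thus $S^3\times[-\delta_0,a)$ is embedded as a collar of the boundary. Removing $S^3\times[-\delta_0,a/2)$ does not change the diffeomorphism type, and leaves a filling of $f^{a/2}$. This proves \eqref{push}.

\smallskip
\textit{Regular homotopies.} Let $f'$ and $f''$ be sufficiently $C^1$-close to $f$. Up to reparametrizations isotopic to the identity, they are graphs in $S^3\times(-a/2,a/2)$. If $f'$ is fillable, then so are $f^{-a}$, then $f^{a/2}$, and then $f''$. So fillability is locally constant on the space of immersions, and is therefore invariant under regular homotopy. The boundary of an embedded ball is fillable at cost $0$, so every hole is fillable.
\end{proof}

\subsection{Step 3: producing more plugs than are used}

The cost of a hole $f$ depends only on $f$, and not on the manifold that supplies the kits. We fix such a cost and call it $c(f)$. It is unchanged if $f$ is composed with an element of $G$.

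\begin{prop}\label{supply}
For every realizable plug there is a hole $f$ with the following property. For every $d\ge1$ there are holes $f^+$ and $f^-$ such that, for every $L\ge1$, there is a structure on a connected sum of copies of $S^1\times S^3$ with $L+2$ open balls removed, for which
\begin{itemize}
\item[(a)] the boundary spheres develop to $f^+$, $f^-$ and $L$ copies of $f$, up to elements of $G$;
\item[(b)] there are at least $dL$ disjoint copies of the plug.
\end{itemize}
\end{prop}

The order of the quantifiers is what matters: $f$ does not depend on $d$, and $f^\pm$ do not depend on $L$.

\begin{proof}
Take a structure on $Z\times S^1$ that bounds formally and contains the plug over a ball $\Delta\subset Z$. Let $\tau:T(Z\times D^2)\to E_\rho$ be the corresponding isomorphism. Whenever a compact three-manifold $H$ is immersed in $Z$, the isomorphism $\tau$ induces a formal structure on $\partial(H\times D^2)$, with corners smoothed. We call this formal structure \textit{standard}.

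By Agol's theorem \cite{Agol}, every closed hyperbolic three-manifold has a finite cover that fibers over the circle. So we may assume that $Z$ is the mapping torus of a diffeomorphism $\varphi$ of a closed connected surface $S$. We may assume that $\varphi$ is the identity near a disk $D\subset S$, whose mapping torus is a solid torus $N\subset Z$. After an isotopy of the fibration, $\Delta$ misses $N$ and a chosen fiber $S$.

\smallskip
\textit{Removing a solid torus.} Let $H=Z\setminus\inte N$, and consider
\[
X=\partial(H\times D^2)=(H\times S^1)\cup(\partial N\times D^2).
\]
Fix a homotopy on $Z\times S^1$ from the standard formal structure to that of our structure. Restrict it to a neighborhood of $H\times S^1$, and extend it to a homotopy of the standard formal structure on $X$. Now apply Theorem \ref{hprin} with $A=H\times S^1$, and with a ball $B\subset\partial N\times D^2$ that misses the chosen fiber. The structure extends from $H\times S^1$ to $X\setminus\inte B$. Let $f$ be the hole along $\partial B$.

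\smallskip
\textit{Enlarging the fiber.} Choose a characteristic subgroup of $\pi_1S$ of finite index at least $d$, and let $S'\to S$ be the corresponding cover. The map $\varphi$ has a lift that is the identity near a chosen lift $D'$ of $D$. Its mapping torus $Z'$ covers $Z$ with degree at least $d$. The solid torus $N'$ swept out by $D'$ maps diffeomorphically to $N$.

We remove only $N'$, and leave the rest of the preimage of $N$ in place. Let $H'=Z'\setminus\inte N'$, and let
\[
X'=\partial(H'\times D^2)=(H'\times S^1)\cup(\partial N'\times D^2).
\]
Give $H'\times S^1$ the structure pulled back from $Z\times S^1$. Give $\partial N'\times D^2$, minus a ball, the structure already constructed on $(\partial N\times D^2)\setminus\inte B$. These fit together, and so do the homotopies of formal structures. Hence $X'$ minus a ball has a structure whose formal structure is homotopic to the standard one. It has the single hole $f$, but it contains at least $d$ disjoint copies of the plug, one over each lift of $\Delta$.

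\smallskip
\textit{Unrolling the base.} The manifold $H'$ fibers over the circle with fiber $F=S'\setminus\inte D'$, a surface with non-empty boundary. Consider $L$ consecutive fundamental domains $F\times[0,L]$ in its infinite cyclic cover, and let
\[
X_L=\partial\big(F\times[0,L]\times D^2\big).
\]
The surface $F$ is a disk with $1$-handles attached. So $X_L$ bounds an orientable five-ball with $1$-handles attached, and is therefore a connected sum of copies of $S^1\times S^3$.

Let $\Sigma=\partial(F\times D^2)$, which is a fiber of $X'$ over the circle. Then $X_L$ is the union of $\Sigma\times[0,L]$ and two caps $F\times D^2$. The middle part consists of $L$ copies of $X'$ cut along $\Sigma$. With $L$ balls removed, it inherits a structure with $L$ holes $f$ and at least $dL$ disjoint copies of the plug.

Near either end, this structure is the one on a one-sided collar of $\Sigma$ in $X'$, which does not depend on $L$. Its formal structure is homotopic to the standard one, and hence extends over the cap. Apply Theorem \ref{hprin}, once and for all, to each cap together with its collar. This extends the structure over each cap minus a ball, and produces the holes $f^+$ and $f^-$.
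\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that an extension $\rho'$ of $\rho$ is the monodromy of a structure on $M_k$. By Lemma \ref{formal}, $\sign(M_k)=0$ and $w_2(\rho')=w_2(M_k)$. Now $\sign(M)=\sign(M_k)$, and restricting the second equation to $M$ minus a ball gives $w_2(\rho)=w_2(M)$.

Conversely, assume \eqref{star}. By Lemma \ref{formal} and Theorem \ref{hprin}, there is a structure with monodromy $\rho$ on $M\setminus\inte B$, with a hole $f_M$ along $\partial B$.

Number the plugs of Proposition \ref{fill} from $1$ to $p$, and let $f_1,\dots,f_p$ be the holes given for them by Proposition \ref{supply}. Set
\[
d=1+\sum_{i=1}^p c(f_i).
\]
This determines holes $f_i^\pm$. Then set
\[
L=1+c(f_M)+\sum_{i=1}^p\big(c(f_i^+)+c(f_i^-)\big).
\]
Let $W$ be the disjoint union of $M\setminus\inte B$ and the $p$ manifolds given by Proposition \ref{supply} for these values of $d$ and $L$. It contains $dL$ disjoint kits, none of which meets $M\setminus\inte B$. The total cost of its holes is
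\[
L\sum_{i=1}^p c(f_i)+c(f_M)+\sum_{i=1}^p\big(c(f_i^+)+c(f_i^-)\big)=L(d-1)+(L-1)<dL .
\]
So we can allot to each hole its own kits, and fill the holes one after another. Each filling lies on the inner side of its hole, and $W$ lies on the other side. Their developing maps agree along the sphere, so the structures glue.

The result is a closed manifold with a structure. It is obtained by $0$-surgeries, away from $M\setminus\inte B$, from the disjoint union of $M$ and connected sums of copies of $S^1\times S^3$. If it is disconnected, take the connected sum of its components, using fact (i) of \S\ref{basic}. We obtain a structure on some $M_k$ that agrees with the original one on $M\setminus\inte B$, and whose monodromy therefore extends $\rho$. Further connected sums with $S^1\times S^3$ give every larger $k$.
\end{proof}

The remaining arguments use the familiar device of moving a free generator by a dense subgroup; compare \cite{GM}.

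\begin{proof}[Proof of Theorem \ref{thm1}]
The necessity of \eqref{star} is part of Theorem \ref{thm2}. Assume \eqref{star}, and let $k$ be large enough that some extension $\rho_1$ of $\rho$ is a monodromy on $M_k$. Let $\rho'$ be any extension of $\rho$.

Since $\rho(\Pi)$ is dense, there are $a_i\in\Pi$ such that $\rho'(x_i)\rho(a_i)$ is as close as we like to $\rho_1(x_i)$. Let $\psi$ be the automorphism of $\Pi*F_k$ that fixes $\Pi$ and sends each $x_i$ to $x_ia_i$. Then $\rho'\circ\psi$ is close to $\rho_1$, so it is a monodromy by fact (ii). By fact (iii), $\psi$ is induced by a diffeomorphism of $M_k$. Hence $\rho'$ is a monodromy.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Corollary \ref{cor1} is Theorem \ref{thm2} for the trivial representation, which is the only representation when $M$ is simply connected.

For Corollary \ref{cor2}(a), take $M=\#r(S^1\times S^3)$ and a surjection $\rho$ from $F_r$ onto the given group. Then \eqref{star} holds, because $M$ has no second cohomology. Apply Theorem \ref{thm1} to the extension that is trivial on $F_k$.

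For (b), choose $h_1,h_2\in G$ such that every nearby pair generates a dense subgroup. Any two elements close enough to the identity, whose logarithms generate the Lie algebra, will do \cite{BG}. Apply Theorem \ref{thm2} to $M_2$. For all large $k\ge4$, we obtain a monodromy $\rho_1$ on $M_k$ with $\rho_1(x_1)=h_1$ and $\rho_1(x_2)=h_2$.

Let $\rho'$ be as in the statement. After permuting the handles, $\rho'(x_3)$ and $\rho'(x_4)$ generate a dense subgroup. Slide the first two handles along words in $x_3$ and $x_4$, so that the images of $x_1$ and $x_2$ become close to $h_1$ and $h_2$. These images now generate a dense subgroup. So we can slide every other handle along a word in $x_1$ and $x_2$, to bring the image of $x_j$ close to $\rho_1(x_j)$. By facts (ii) and (iii), $\rho'$ is a monodromy.
\end{proof}

\end{document}
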